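\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\F}{\mathbb F}
\newcommand{\val}{\operatorname{val}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\FPT}{\mathrm{FPT}}
\newcommand{\Wone}{\mathrm{W[1]}}

\title{\bfseries Birthday Hardness for Densest $k$-Subgraph\\
from $\FPT\ne\Wone$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Birthday reductions show that dense subgraphs are hard to find, under
assumptions on the exponential complexity of 3SAT.  We prove a hardness
theorem of this kind from $\FPT\ne\Wone$.  For every constant $C$ we give
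a deterministic polynomial-time reduction from $k$-Clique on $n$ vertices,
for $k\le(\log n)^{1/100}$, to the following problem: distinguish
$N$-vertex graphs containing a complete bipartite graph $K_{K,K}$ from
graphs whose largest $2K$-vertex density satisfies
\[
 \rho^*(2K)\le(\log N)^{-C}.
\]
Consequently, unless $\FPT=\Wone$, no polynomial-time algorithm
approximates Densest $k$-Subgraph within any power of $\log N$, even when
the optimum has density above $1/2$.  Conversely, the gap problem reduces
in randomized polynomial time to finding cliques of size $O(\log^2N)$.

The main step is a soundness theorem for selections that give many answers
to some questions and none to others.  It charges both kinds of deviation
to the dimension of a vector space.  The proof does not use the PCP
theorem.  We do not obtain perfect completeness or a polynomial ratio.
\end{abstract}

\section{Introduction}

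\paragraph{Why the assumption matters.}
Densest $k$-Subgraph asks for a set of vertices of prescribed size that
induces as many edges as possible.  A graph containing a balanced biclique
of that size can be distinguished from a graph with only sparse subgraphs
of that size in quasi-polynomial time.  This dense form of the problem is
therefore unlikely to be NP-hard.  Its worst-case lower bounds come from
birthday reductions~\cite{AIM,BKRW,Man}, which turn a formula into a graph
of subexponential size and so need an exponential lower bound for 3SAT.

The Exponential Time Hypothesis was refuted in October 2026;
see~\cite{MIT} for an account.  Manurangsi's theorem~\cite{Man} now rests
on Almost-ETH, which excludes time $2^{n^{1-\gamma}}$ for 3SAT for every
$\gamma>0$.  Popa~\cite{Popa} sharpened the soundness analysis of the same
graph and left its consequences for hardness open.  We ask whether the
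hardness of finding dense subgraphs needs any hypothesis about the
exponent of 3SAT.

\paragraph{Hardness from small cliques: the main result.}
Write $\rho^*(2K)$ for the largest edge density of a subgraph on $2K$
vertices.  We reduce $k$-Clique, for $k\le(\log n)^{1/100}$, in polynomial
time to the gap
\begin{equation}\label{eq:gap}
 \boxed{\ \Gamma\supseteq K_{K,K}
 \qquad\text{versus}\qquad \rho^*(2K)\le(\log N)^{-C}.\ }
\end{equation}
A polynomial-time algorithm for \eqref{eq:gap} would give $\FPT=\Wone$
and would also refute Almost-ETH.  Thus either assumption suffices.  To
our knowledge, $\FPT\ne\Wone$ was previously known to exclude only
approximation ratios close to one, through NP-hardness on general
instances~\cite{Rash}.

\paragraph{Two obstacles.}
The first obstacle is that the adjacency matrix of the source graph is an
arbitrary table.  An address in it has $\Theta(\log n)$ bits, so a vertex
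of a polynomial-size graph has room for only a constant number of lookups.
These must detect one missing edge among $\binom k2$ pairs.  Passing a
curve through the pairs reduces all the checks to a single lookup in a
low-degree extension of the table.

The second obstacle is the one studied in~\cite{BKRW,Man,Popa}: a selected
subgraph may answer one question many times and ignore the others.  Here
it is especially severe.  There are only polylogarithmically many lookups,
and each has polynomially many accepting answers.  The answers to a single
lookup outnumber an entire honest solution.

\paragraph{The mechanism: a dimension budget.}
We attach a subspace to each answer, so that all honest answers lie in one
space of small dimension.  Two inconsistent answers increase this
dimension.  An adversary could try to pay for the increase by dropping
other information, so each answer also carries many short strips of a
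bivariate polynomial.  Honest vertical and horizontal strips overlap, and
their overlaps are charged once.  An entropy inequality shows that many
different strips in the same position overlap very little.  Dropping a
position therefore loses more than it saves.  A small-bias space then
converts the dimension budget into a bound on edge density.

\paragraph{Scope of the results.}
The completeness in \eqref{eq:gap} is a biclique, of density just above
$1/2$.  Under Almost-ETH, Manurangsi obtains a clique and the much larger
ratio $2^{(\log N)^{1-\varepsilon}}$.  Our gain is the weaker assumption
and the polynomial running time of the reduction.  The size $K$ grows
with $n$, so the theorem concerns polynomial-time algorithms and does not
prove the Parameterized Inapproximability Hypothesis~\cite{LRSZ}.

\paragraph{Roadmap.}
Section~\ref{sec:statements} gives the definitions and statements, and
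Section~\ref{sec:guide} outlines the accounting.  The three steps of the
reduction occupy Sections~\ref{sec:lookup}--\ref{sec:graph}.
Section~\ref{sec:related} discusses earlier work, and
Appendix~\ref{sec:converse} proves the converse reduction.

\section{Models and theorem statements}\label{sec:statements}

\paragraph{The gap problem.}
Graphs are simple and unweighted.  The density of a set of $u$ vertices is
its number of edges divided by $\binom u2$.  We write $\log$ for the
binary logarithm; entropies use $\ln$.

\begin{theorem}[Small cliques reduce to dense subgraphs]\label{thm:main}
For every constant $C\ge1$ there is a deterministic polynomial-time
algorithm that, given a graph $G$ on $n$ vertices, with $n$ sufficiently
large, and an integer $2\le k\le(\log n)^{1/100}$, outputs a bipartite
graph $\Gamma$ on $N$ vertices and an integer $K\le N/2$ such that:
\begin{enumerate}
\item if $G$ has a $k$-clique, then $\Gamma$ contains $K_{K,K}$;
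\item otherwise every $2K$-vertex subgraph of $\Gamma$ has density at most
$(\log N)^{-C}$.
\end{enumerate}
\end{theorem}

\begin{corollary}[Hardness of approximation]\label{cor:hard}
Suppose that, for some constant $C$, a polynomial-time algorithm
approximates Densest $k$-Subgraph within $(\log N)^C$ on instances whose
optimum has density above $1/2$.  Then $\FPT=\Wone$, and Almost-ETH is
false.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with exponent $C+1$.  The algorithm then
decides $k$-Clique in polynomial time for $k\le(\log n)^{1/100}$.  By
adding isolated vertices, it decides every instance in time
$\poly(n+2^{k^{100}})$.  Hence $\FPT=\Wone$.

Given a 3CNF with $m$ clauses, split the clauses into
$k=\lfloor m^{1/101}\rfloor$ groups of nearly equal size.  Make a vertex
for each satisfying assignment of each group, and join consistent
assignments of different groups.  The graph has $2^{O(m/k)}$ vertices, and
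it has a $k$-clique exactly when the formula is satisfiable.  So 3SAT can
be decided in time $2^{O(m^{100/101})}$.  This refutes Almost-ETH, which
may equivalently be stated in terms of clauses~\cite[Lemma~4]{Man}.
\end{proof}

\begin{proposition}[The converse reduction]\label{prop:converse}
Distinguishing bipartite graphs that contain $K_{K,K}$ from those with
$\rho^*(2K)\le1/2000$ reduces in randomized polynomial time to $k$-Clique
with $k=O(\log^2N)$.  It can also be done in deterministic time
$N^{O(\log N)}$.
\end{proposition}

Thus the gap problem lies between two versions of Clique, each with a
polylogarithmic clique size.

\paragraph{Test systems and span systems.}
Let $\F$ be the field with $q=2^\ell$ elements.  A \emph{test system} of
shape $(M,B)$ specifies, for each $t\in\F$, a matrix
$A_t\in\F^{3\times M}$ and an arbitrary set
$U_t\subseteq\F^{3\times B}$.  Its value is
\[
 \val=\max_{W\in\F^{M\times B}}\ \Pr_{t\in\F}[A_tW\in U_t].
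\]
A \emph{span system} is an indexed family $(V_e)_{e\in\mathcal E}$ of
subspaces of an $\F$-vector space $V$.  We call the indices $e$
\emph{items}, and put
\[
 \cov(\Delta)=\max\Bigl\{|\mathcal X|:\mathcal X\subseteq\mathcal E,\
 \dim\sum_{e\in\mathcal X}V_e\le\Delta\Bigr\}.
\]
The value of a test system refers to a single witness $W$.  In contrast,
$\cov$ allows an arbitrary selection of items.  The next theorem passes
from the first quantity to the second.

\begin{theorem}[Rank-weighted multi-answer soundness]\label{thm:rank}
Let $\ell\ge6$, and put
\begin{equation}\label{eq:params}
 j=32M\ell,\qquad \kappa=jM,\qquad h=2Mj^3,\qquad
 \Delta=\tfrac98h^2,\qquad L=qh^{2j}.
\end{equation}
Let $s$ be an integer with $s\ge8h$ and $hs<q$, and let $B=(\kappa s)^2$.
From a test system of shape $(M,B)$ one can construct, in time $q^{O(B)}$,
a span system such that $\cov(\Delta)\ge L$ if $\val=1$, and in every case
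\[
 \boxed{\cov(\Delta)\le3\max\{\val,1/q\}\,L.}
\]
\end{theorem}

\section{Proof guide: why repeated answers do not pay}\label{sec:guide}

\paragraph{What an item contains.}
Regard the rows of $W$ as $M$ bivariate polynomials, evaluated on a grid
that is cut into $h\times h$ tiles.  An item contains an accepting answer
to one test, together with claimed values on $j$ vertical strips and $j$
horizontal strips.  A strip is much shorter than a row of $W$, so an item
has length $O(B)$.  A witness passing every test gives $L=qh^{2j}$ items.

\paragraph{The two charges.}
Every distinct labelled tile costs one dimension.  An honest selection
pays $h^2$ for its tiles.  In addition, at each of the $h$ vertical
positions we record the linear equations on $W$ that the selected answers
and strips assert there.  These equations cost their rank, multiplied by a
weight.  An honest selection has rank $M$ at each position, and the weight
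makes its total charge $h^2/8$.

\paragraph{The possible trades.}
Suppose a selection leaves a fraction $x$ of the vertical positions empty.
Suppose also that its test answers contradict one another in $R$
independent directions.  Up to a constant factor, the effects are as
follows.
\begin{center}
\small
\begin{tabular}{@{}lll@{}}
\toprule
deviation & effect on the budget & factor in the item count\\
\midrule
empty positions & frees $xh^2/8$ dimensions & at most $e^{jx/4}$\\
empty positions & horizontal strips lose shared tiles & at most $e^{-jx/2}$\\
contradictions & uses $Rh^2/(16M)$ dimensions & at most $q^{-4R}$\\
contradictions & permits more answers per test & at most $q^{3R}$\\
\bottomrule
\end{tabular}
\end{center}
Empty positions give no net gain, and any contradiction loses a factor
$q$.  If there is no contradiction, all selected answers come from one
witness.

\section{Testing a clique with one lookup}\label{sec:lookup}

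Fix $C$, $G$, $n$ and $k$ as in Theorem~\ref{thm:main}.  Put
$\Lambda=\log n$ and
\[
 b=\lceil\Lambda^{1/100}\rceil,\quad
 m=\lceil\Lambda/\log b\rceil,\quad
 \ell=\lceil(C+3)\log\Lambda\rceil,\quad
 r=4bk^2,\quad M=k+r.
\]
Define $j,\kappa,h,\Delta,L$ by \eqref{eq:params}, and let
$s=\lceil\sqrt m/\kappa\rceil$ and $B=(\kappa s)^2$.
We have $M\le10\Lambda^{0.03}$, $\kappa\le\Lambda^{0.06+o(1)}$,
$h\le\Lambda^{0.12+o(1)}$ and $s\ge\Lambda^{0.44-o(1)}$.  For large $n$
it follows that
\begin{equation}\label{eq:sizes}
 \ell\ge6,\quad s\ge8h,\quad hs<q,\quad m\le B\le4m,\quad
 q^B=n^{O(C)},\quad \Delta\le\Lambda^{1/4}.
\end{equation}

\begin{lemma}[Batched edge test]\label{lem:lookup}
In polynomial time one can construct a test system of shape $(M,B)$ whose
value is $1$ if $G$ has a $k$-clique, and at most $\Lambda^{-C-1}$
otherwise.
\end{lemma}
\begin{proof}
\emph{Step 1: a polynomial whose zeros are the edges.}
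Choose $H\subseteq\F$ of size $b$, and identify the vertices of $G$ with
distinct points of $H^m$.  Let $E(u,v)$ be the polynomial of individual
degree less than $b$ that equals $0$ on adjacent pairs and $1$ on the rest
of $H^m\times H^m$.  Put $g(X)=\prod_{a\in H}(X-a)$.  Let $\mathrm N_d$ be
the norm form of the degree-$d$ extension of $\F$.  It has $d$ variables
and degree $d$, and its only zero in $\F^d$ is the origin.  Define
\[
 \Phi(u,v)=\mathrm N_2\Bigl(E(u,v),\
 \mathrm N_{2m}\bigl(g(u_1),\dots,g(u_m),g(v_1),\dots,g(v_m)\bigr)\Bigr).
\]
Then $\deg\Phi\le4mb$.  For $u,v\in\F^m$, we have $\Phi(u,v)=0$ exactly
when $u$ and $v$ are adjacent vertices of $G$.  By \eqref{eq:sizes}, the
table of $\Phi$ can be computed in polynomial time.

\emph{Step 2: the tests.}
Choose distinct points $t_{ii'}\in\F$ for $1\le i<i'\le k$.  Let
$\lambda_{ii'}$ be their Lagrange polynomials, and put
$Z(T)=\prod_{i<i'}(T-t_{ii'})$.  Given $W\in\F^{M\times B}$, let
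$v_1,\dots,v_k\in\F^m$ be the first $m$ coordinates of its first $k$ rows.
Read its other rows as polynomials $Q_0,\dots,Q_{r-1}$ of degree less than
$B$.  Set
\[
 u(T)=\sum_{i<i'}\lambda_{ii'}(T)v_i,\qquad
 v(T)=\sum_{i<i'}\lambda_{ii'}(T)v_{i'},\qquad
 Q(T)=\sum_{i<r}T^{iB}Q_i(T).
\]
For fixed $t$, the vectors $u(t)$ and $v(t)$ and the polynomial
$\sum_it^{iB}Q_i$ can be read from three linear combinations of the rows
of $W$.  Let $A_t$ list these combinations.  Evaluating the third at $t$
gives $Q(t)$.  Let $U_t$ be the set of answers for which
\begin{equation}\label{eq:test}
 \Phi(u(t),v(t))=Z(t)Q(t).
\end{equation}

\emph{Step 3: completeness and soundness.}
If $v_1,\dots,v_k$ is a clique, then $\Phi(u(T),v(T))$ vanishes at every
$t_{ii'}$ and has degree less than $4mbk^2\le rB$.  Its quotient by $Z$
supplies a $Q$ for which every test passes.

If $G$ has no $k$-clique, then for every $W$ some pair has
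$\Phi(v_i,v_{i'})\ne0$.  So \eqref{eq:test} fails at $t_{ii'}$.  The
difference of its two sides is therefore a nonzero polynomial of degree at
most $k^2+rB\le\Lambda^2$.  At most a fraction
$\Lambda^2/q\le\Lambda^{-C-1}$ of the tests pass.
\end{proof}

\section{Rank-weighted counting of multiple answers}\label{sec:rank}

This section proves Theorem~\ref{thm:rank}.  With its parameters, put
\[
 D=\kappa s,\qquad \eta=\frac{2\kappa}h=\frac1{j^2},\qquad
 \zeta=\frac1{8j},\qquad \omega=\frac h{8M}=\frac{j^3}4.
\]
Thus $B=D^2$, the weight $\omega$ is a positive integer, and
$\Delta=h^2+\omega hM$.  Since $j\ge192$ and $4h\le j^4$, we have
$\ln(4h)\le4\ln j\le j/8$.  Hence
\begin{equation}\label{eq:zeta}
 \eta\ln(4h)\le\zeta.
\end{equation}

\subsection{Short lists keep their size under evaluation}

Let $\gamma$ generate $\F^\times$.  For $0\le\theta<h$ put
$I_\theta=\{\gamma^{\theta s+i}:0\le i<s\}$.  These blocks are disjoint
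because $hs<q$.  For any $d\ge1$, let $\pi_\theta$ be the linear map that
evaluates a tuple in $(\F[X]_{<D})^d$ on $I_\theta$.

The first lemma is the subspace design of Guruswami and
Kopparty~\cite{GK}.  We include its proof.

\begin{lemma}[Dimension preservation]\label{lem:design}
If $U\subseteq(\F[X]_{<D})^d$ is a subspace of dimension at most $4h$,
then
\[
 \sum_\theta\dim\pi_\theta U\ge(1-\eta)h\dim U.
\]
\end{lemma}
\begin{proof}
Put $R=\dim U$ and $c_\theta=\dim(U\cap\ker\pi_\theta)$.  We must show
$\sum_\theta c_\theta\le2\kappa R$, and may assume $R\ge1$.

First let $d=1$.  For a basis $P_1,\dots,P_R$, consider
$\det\bigl(P_a(\gamma^iX)\bigr)_{1\le a\le R,\ 0\le i<R}$.
A change of basis multiplies this polynomial by a nonzero constant.  For a
monic basis with distinct degrees, its leading coefficient is the
Vandermonde determinant of the distinct elements $\gamma^{\deg P_a}$.  So
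the polynomial is nonzero, and its degree is at most $RD$.  Now use a
basis with $c_\theta$ members in $\ker\pi_\theta$.  The corresponding rows
vanish at each of the first $s-R+1$ points of $I_\theta$, so each such
point is a root of multiplicity at least $c_\theta$.  Since $R\le s/2$,
\[
 \sum_\theta c_\theta\le\frac{RD}{s-R+1}\le2\kappa R.
\]

For $d>1$, let $U'$ and $U''$ be the kernel and image of the projection of
$U$ onto the last component.  Then $\dim U=\dim U'+\dim U''$ and
$c_\theta\le\dim(U'\cap\ker\pi_\theta)+\dim(U''\cap\ker\pi_\theta)$.
Induction on $d$ completes the proof.
\end{proof}

We pass from dimensions to cardinalities by a discrete Brascamp--Lieb
inequality~\cite{CDKSY,BCDZ}, again with a proof.

\begin{lemma}[Cardinality preservation]\label{lem:lossless}
If $E\subseteq(\F[X]_{<D})^d$ is any set with $|E|\le4h$, then
\[
 \boxed{\sum_\theta|\pi_\theta E|\ge(1-\zeta)h|E|.}
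\]
\end{lemma}
\begin{proof}
Assume $E\ne\varnothing$, and let $S$ be its span, so $\dim S\le4h$.  For
a random variable $Z$ in $S$, put
\[
 \Psi(Z)=\sum_\theta\mathsf H(\pi_\theta Z)-(1-\eta)h\,\mathsf H(Z).
\]
This is a continuous function of the law of $Z$, and it attains a minimum
$\mu$.  For independent $Z$ and $Z'$, the chain rule gives
\begin{align*}
 \mathsf H(Z)+\mathsf H(Z')&=\mathsf H(Z+Z')+\mathsf H(Z\mid Z+Z'),\\
 \mathsf H(\pi_\theta Z)+\mathsf H(\pi_\theta Z')
 &\ge\mathsf H(\pi_\theta(Z+Z'))+\mathsf H(\pi_\theta Z\mid Z+Z').
\end{align*}
The inequality holds because $Z+Z'$ determines $\pi_\theta(Z+Z')$.  Each
conditional law of $Z$ has $\Psi\ge\mu$, so
\[
 \Psi(Z)+\Psi(Z')\ge\Psi(Z+Z')+\mu.
\]
Thus a sum of independent minimizers is a minimizer.  Translates and
nonzero scalar multiples of a minimizer are minimizers too.

Take a minimizer whose support contains $0$, and let $U$ be the span of
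its support.  Add independent copies of all its nonzero scalar multiples.
The resulting minimizer has support that contains $0$ and generates $U$ as
an additive group.  Its convolution powers converge to the uniform law on
$U$, which is therefore a minimizer.  Lemma~\ref{lem:design} now gives
$\mu\ge0$.

For $Z$ uniform on $E$, this yields
$\sum_\theta\ln|\pi_\theta E|\ge(1-\eta)h\ln|E|$.  By AM--GM and
\eqref{eq:zeta},
\[
 \frac1h\sum_\theta|\pi_\theta E|\ge|E|^{1-\eta}
 \ge(1-\eta\ln(4h))|E|\ge(1-\zeta)|E|.\qedhere
\]
\end{proof}

\subsection{The span system and its completeness}

Identify $\F^B$ with the polynomials in $X,Y$ of degree less than $D$ in
each variable.  For $z\in\F^B$, write
$\pi_\theta z\in(\F[Y]_{<D})^{I_\theta}$ for its restriction to
$X\in I_\theta$.  This is the map of Lemma~\ref{lem:design}, with $z$
viewed as a $D$-tuple of polynomials in $X$.

\paragraph{Strips and tiles.}
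A \emph{tile} is a triple $(\theta,\theta',c)$ with
$c\in\F^{[M]\times I_\theta\times I_{\theta'}}$.
\begin{itemize}
\item A \emph{vertical strip} is a pair $(\theta,a)$ with
$a\in(\F[Y]_{<D})^{[M]\times I_\theta}$.  Its $h$ tiles are
$(\theta,\theta',\pi_{\theta'}a)$ for $0\le\theta'<h$.
\item A \emph{horizontal strip} is a pair $(\theta',a')$ with
$a'\in(\F[X]_{<D})^{[M]\times I_{\theta'}}$.  Its $h$ tiles are
$(\theta,\theta',\pi_\theta a')$ for $0\le\theta<h$.
\end{itemize}

\paragraph{Items.}
An item $e$ consists of an \emph{answer} $(t,z)$, where $t\in\F$ and
$z=(z_1,z_2,z_3)\in U_t$, an ordered list of $j$ vertical strips, and an
ordered list of $j$ horizontal strips.  Repetitions are allowed, and no
consistency is required.

\paragraph{Subspaces.}
Let $T_e$ be the coordinate subspace of $\F^{\{\text{tiles}\}}$ spanned by
the tiles of all strips in $e$.  For each $\theta$, let
\[
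 Y_{e,\theta}\subseteq\F^M\oplus(\F[Y]_{<D})^{I_\theta}
\]
be spanned by the following vectors:
\begin{itemize}
\item $(A_{t,i},\pi_\theta z_i)$ for $i=1,2,3$, where $A_{t,i}$ is row $i$
of $A_t$;
\item $(\mathbf e_i,a_i)$ for every $i\in[M]$ and every vertical strip
$(\theta,a)$ of $e$ at position $\theta$, where $\mathbf e_i$ is the
$i$th unit vector and $a_i$ is the $i$th component of $a$.
\end{itemize}
Define
\[
 V_e=T_e\oplus\bigoplus_\theta(Y_{e,\theta})^{\oplus\omega}.
\]
Suppose a selection $\mathcal X$ uses $P$ distinct tiles, and put
$Y_\theta=\sum_{e\in\mathcal X}Y_{e,\theta}$.  Then
\begin{equation}\label{eq:dim}
 \dim\sum_{e\in\mathcal X}V_e=P+\omega\sum_\theta\dim Y_\theta.
\end{equation}

The strips of an item contain $2jMsD=2B$ field elements, and a tile
contains $Ms^2\le B$.  Also $h^{2j}\le q^B$.  So the number of items and
the dimension of the ambient space are $q^{O(B)}$, as is the construction
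time.

\paragraph{Completeness.}
Let $W$ pass every test.  Select all items whose answer is $(t,A_tW)$ for
some $t$ and whose strips are restrictions of $W$.  There are
$qh^{2j}=L$ of them.  They use exactly $h^2$ tiles.  Each $Y_\theta$ is
the $M$-dimensional graph $\{(c,\pi_\theta(cW)):c\in\F^M\}$.  By
\eqref{eq:dim}, the total dimension is $h^2+\omega hM=\Delta$.

\subsection{Soundness for an arbitrary selection}

Let $\mathcal X\ne\varnothing$ be a selection of dimension at most
$\Delta$.  Let $E_\theta$ be the set of labels $a$ of its vertical strips
at position $\theta$.  Define $E'_{\theta'}$ in the same way for
horizontal strips.  Put
\[
 \alpha=\frac1h\sum_\theta|E_\theta|,\qquad
 \beta=\frac1h\sum_{\theta'}|E'_{\theta'}|,\qquad
 x=\frac{|\{\theta:E_\theta=\varnothing\}|}h,\qquad p=\frac P{h^2}.
\]
Let $\mathcal Z$ be the set of answers $(t,z)$ occurring in $\mathcal X$.
An item is determined by its answer and its strips, so
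\begin{equation}\label{eq:count}
 |\mathcal X|\le|\mathcal Z|\,(\alpha\beta)^jh^{2j}.
\end{equation}
Let $U\subseteq\F^M\oplus\F^B$ be the span of all $(A_{t,i},z_i)$ with
$(t,z)\in\mathcal Z$ and $i\le3$.  The contradictions among the answers
are measured by
\[
 U_0=\{y\in\F^B:(0,y)\in U\},\qquad R=\dim U_0.
\]

\begin{lemma}[Empty positions lose shared tiles]\label{lem:tiles}
We have $\alpha\beta\le e^{1/j}(1-x/2)\,p^2$.
\end{lemma}
\begin{proof}
Every list $E_\theta$ or $E'_{\theta'}$ has fewer than $4h$ members.
Otherwise Lemma~\ref{lem:lossless}, applied to $4h$ of them, would give at
least $(1-\zeta)4h^2>\Delta$ tiles.  So that lemma applies to every list,
and
\[
 p\ge(1-\zeta)\alpha,\qquad p\ge(1-\zeta)\beta.
\]

For fixed $\theta'$, the nonnegative losses
$|E'_{\theta'}|-|\pi_\theta E'_{\theta'}|$ sum to at most
$\zeta h|E'_{\theta'}|$.  Hence the horizontal strips at $\theta'$ have at
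least $(x-\zeta)h|E'_{\theta'}|$ distinct tiles at positions $\theta$ with
$E_\theta=\varnothing$.  No selected vertical strip has a tile at such a
position.  Adding the two disjoint counts gives
\[
 p\ge(1-\zeta)\alpha+(x-\zeta)\beta.
\]

Put $p'=p+\zeta(\alpha+\beta)$.  The preceding inequalities give
$\alpha+x\beta\le p'$, $\beta\le p'$ and $p'\le(1+4\zeta)p$.  With
$u=\beta/p'\in[0,1]$, we obtain
\[
 \alpha\beta\le(p')^2(u-xu^2)\le(p')^2(1-x/2).
\]
The last inequality is affine in $x$ and holds at $x=0$ and $x=1$.
Finally, $(1+4\zeta)^2\le e^{8\zeta}=e^{1/j}$.
\end{proof}

\begin{lemma}[Contradictions use the budget]\label{lem:budget}
We have $\displaystyle p\le1+\frac x8-\frac R{16M}$.
\end{lemma}
\begin{proof}
The space $Y_\theta$ contains $0\oplus\pi_\theta U_0$.  If
$E_\theta\ne\varnothing$, it also projects onto $\F^M$.  Therefore
\[
 \dim Y_\theta\ge M\cdot\mathbf 1_{\{E_\theta\ne\varnothing\}}
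 +\dim\pi_\theta U_0.
\]
If $R\ge4h$, Lemma~\ref{lem:design} applied to a $4h$-dimensional
subspace of $U_0$ gives
$\sum_\theta\dim Y_\theta\ge(1-\eta)4h^2>\Delta$, contrary to
\eqref{eq:dim}.  So $R<4h$, and the same lemma gives
$\sum_\theta\dim\pi_\theta U_0\ge hR/2$.  By \eqref{eq:dim},
\[
 ph^2+\omega\bigl((1-x)hM+hR/2\bigr)\le h^2+\omega hM.
\]
Substitute $\omega=h/(8M)$ and divide by $h^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
It remains to bound $|\mathcal X|$.  Lemmas~\ref{lem:tiles}
and~\ref{lem:budget}, with $1+y\le e^y$, give
\[
 \alpha\beta\le
 \exp\Bigl(\frac1j-\frac x2+\frac x4-\frac R{8M}\Bigr).
\]
Since $j=32M\ell$, we get $(\alpha\beta)^j\le e^{1-4\ell R}\le3q^{-4R}$.
By \eqref{eq:count},
\begin{equation}\label{eq:final}
 \boxed{\frac{|\mathcal X|}L\le3q^{-4R}\,\frac{|\mathcal Z|}q.}
\end{equation}

Two answers $(t,z)$ and $(t,z')$ in $\mathcal Z$ satisfy
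$z_i-z'_i\in U_0$ for each $i$.  Thus $|\mathcal Z|\le q^{1+3R}$.  If
$R\ge1$, the right side of \eqref{eq:final} is at most $3/q$.

If $R=0$, then $U$ is the graph of a linear map from a subspace of $\F^M$
to $\F^B$.  Extend this map to $c\mapsto cW$ on all of $\F^M$.  Every
answer in $\mathcal Z$ has the form $(t,A_tW)$, with $A_tW\in U_t$.  Hence
$|\mathcal Z|\le q\cdot\val$, and the right side of \eqref{eq:final} is
at most $3\val$.
\end{proof}

\section{From a dimension budget to edge density}\label{sec:graph}

A multiset $\Omega\subseteq\F_2^d$ is \emph{$\varepsilon$-biased} if every
nontrivial character has average at most $\varepsilon$ in absolute value
on $\Omega$.  Such a multiset can be constructed in time
$\poly(d/\varepsilon)$~\cite{NN,AGHP}.  The indicator of a subspace of
codimension $c$ is an average of $2^c$ characters.  So the fraction of
$\Omega$ in that subspace is within $\varepsilon$ of $2^{-c}$.

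\begin{lemma}[Kernel graph]\label{lem:graph}
Let a span system, positive integers $\Delta$ and $L$, and
$\delta\in(0,1)$ be given.  Put
$\tau=\lceil(\Delta+3)\log(2/\delta)\rceil$.  In time polynomial in
$|\mathcal E|$, $\dim V$, $L$ and $q^{\tau(\Delta+1)}$, one can construct
a bipartite graph $\Gamma$ and an integer $K\le|V(\Gamma)|/2$ such that:
\begin{enumerate}
\item if $\cov(\Delta)\ge L$, then $\Gamma$ contains $K_{K,K}$;
\item if $\cov(\Delta)\le\delta L$, then $\rho^*(2K)\le6\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The graph.}
Put $\varepsilon=q^{-\tau(\Delta+1)}$.  Let $\Omega$ be an
$\varepsilon$-biased multiset in the space of $\F_2$-linear maps
$f:V\to\F_2^\tau$.  For an $\F$-subspace $S\subseteq V$,
\begin{equation}\label{eq:bias}
 \Bigl|\Pr_{f\in\Omega}[f(S)=0]-q^{-\tau\dim S}\Bigr|\le\varepsilon.
\end{equation}
Set $K=|\Omega|L$.  The left side has $|\Omega|$ copies of each item.  The
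right side has $2Lq^{\tau\Delta}$ copies of each member of $\Omega$, and
so has $2Kq^{\tau\Delta}$ vertices.  Join copies of $e$ and $f$ when
$f(V_e)=0$.

\emph{Completeness.}
Suppose $L$ items lie in a subspace $S$ of dimension at most $\Delta$.
They have $K$ copies.  By \eqref{eq:bias}, at least a fraction
$q^{-\tau\Delta}/2$ of $\Omega$ vanishes on $S$.  This gives at least $K$
common neighbors.

\emph{Soundness.}
Fix a set of $2K$ vertices, and let $A$ be its left part, which we may
assume is nonempty.  Call $f$ \emph{heavy} if it has at least $2\delta K$
neighbors in $A$.  By assumption, a subspace of dimension at most $\Delta$
contains $V_e$ for at most $\delta K$ left vertices $e$.

Sample $\Delta+1$ vertices independently and uniformly from $A$, and fix a
heavy $f$.  While the span of the samples has dimension at most $\Delta$,
at least $\delta K$ neighbors of $f$ in $A$ would enlarge it.  Once its
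dimension exceeds $\Delta$, we only ask that later samples be neighbors of
$f$.  So with probability at least $(\delta/2)^{\Delta+1}$, all samples
are adjacent to $f$ and their span has dimension greater than $\Delta$.

On the other hand, \eqref{eq:bias} shows that any fixed span of dimension
greater than $\Delta$ is killed by at most a fraction $2\varepsilon$ of
$\Omega$.  Double counting bounds the fraction of heavy maps by
$2\varepsilon(2/\delta)^{\Delta+1}$.  The number of heavy right vertices
is therefore at most
\[
 2Kq^{\tau\Delta}\cdot2\varepsilon(2/\delta)^{\Delta+1}
 =4Kq^{-\tau}(2/\delta)^{\Delta+1}\le\delta K.
\]
Heavy vertices contribute at most $2\delta K^2$ edges to the selected set,
and its other right vertices contribute at most $4\delta K^2$.  Since
$\binom{2K}2\ge K^2$, the density is at most $6\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Lemma~\ref{lem:lookup} and then Theorem~\ref{thm:rank}, whose
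hypotheses hold by \eqref{eq:sizes}.  This takes time
$q^{O(B)}=n^{O(C)}$.  Put $\delta=3\Lambda^{-C-1}$.  The resulting span
system has $\cov(\Delta)\ge L$ if $G$ has a $k$-clique, and
$\cov(\Delta)\le\delta L$ otherwise.

Now apply Lemma~\ref{lem:graph}.  Since $\Delta\le\Lambda^{1/4}$,
\[
 \log q^{\tau(\Delta+1)}=O(\Lambda^{1/2}\log^2\Lambda)=o(\log n).
\]
The whole construction therefore takes polynomial time, and
$\log N=O(\Lambda)$.  If $G$ has no $k$-clique, then
\[
 \rho^*(2K)\le18\Lambda^{-C-1}\le(\log N)^{-C}
\]
for all sufficiently large $n$.
\end{proof}

\section{Comparison with prior work}\label{sec:related}

\paragraph{Birthday graphs.}
Birthday repetition was introduced by Aaronson, Impagliazzo and
Moshkovitz~\cite{AIM}.  Braverman, Ko, Rubinstein and
Weinstein~\cite{BKRW} used it to obtain a small constant gap for Densest
$k$-Subgraph with perfect completeness.  Manurangsi~\cite{Man} obtained
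an almost polynomial gap, and Popa~\cite{Popa} improved the soundness
exponent of his graph.  These reductions read many variables of a short
PCP and test many constraints at once.  Our source problem permits only a
constant number of table lookups per vertex, and we use a different graph.
We keep the idea, central to~\cite{Popa}, of charging missing and repeated
answers to one quantity.  Here that quantity is dimension.

\paragraph{Other assumptions.}
The best known polynomial-time ratio for Densest $k$-Subgraph is
$O(N^{1/4+\varepsilon})$~\cite{BCCFV}.  Khot~\cite{Khot} excluded an
approximation scheme unless NP has randomized subexponential algorithms.
Rashkovits~\cite{Rash} derives NP-hardness for some constant factor from
OpenAI's work on Uniform Sparsest Cut, and reports a similar result of
Czupor.  By Proposition~\ref{prop:converse}, NP-hardness cannot extend to
the gap \eqref{eq:gap} unless NP has quasi-polynomial algorithms.  Large
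gaps on dense instances also follow from planted clique
hypotheses~\cite{AAMMW,MRS}, which are average-case assumptions.

\paragraph{Parameterized reductions.}
Lin~\cite{Lin} proved that $k$-Biclique is $\Wone$-hard using threshold
graphs, in which adding one vertex to a set sharply reduces its common
neighborhood.  Lemma~\ref{lem:graph} applies this idea with dimension in
place of cardinality.  Lin's gap is one-sided and does not force low
density; Theorem~\ref{thm:rank} supplies the gap on the other side.
Molter~\cite{Molter} recovers several exact running-time lower bounds
from $\FPT\ne\Wone$ after the refutation of ETH.

\paragraph{Sources of the tools.}
Combining queries along a curve is standard in PCP
constructions~\cite{ALMSS}.  The subspace design in
Lemma~\ref{lem:design} is from~\cite{GK}.  The passage from subspaces to
arbitrary sets is the discrete Brascamp--Lieb principle~\cite{CDKSY},
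which Brakensiek, Chen, Dhar and Zhang~\cite{BCDZ} applied to list
recovery of subspace-design codes.  Our proof of it uses the doubling
method of Geng and Nair~\cite{GN}.  Lemma~\ref{lem:lossless} is a lossless
expansion statement in the sense of~\cite{GUV}.  What we add is the span
system of Section~\ref{sec:rank}, its soundness analysis, and the
resulting reduction.

\section{Discussion and open problems}

The dense gap problem is at least as hard as finding cliques of size
$(\log n)^{1/100}$.  Under randomized reductions, it is no harder than
finding cliques of size $O(\log^2n)$.  We have not optimized either
exponent, and it would be interesting to make them meet.

Perfect completeness from $\FPT\ne\Wone$ remains open.  Our soundness
argument uses separate size budgets on the two sides.  Pairing a left
vertex with a right vertex would turn the biclique into a clique, but it
would let an adversary trade one budget against the other.

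The polylogarithmic ratio comes from Lemma~\ref{lem:lookup}.  The degree
of the extended table must be nearly logarithmic to keep the witness
short, and the field must then have polylogarithmic size to keep the table
polynomial.  A larger ratio would require a different way to combine the
lookups.  Polynomial-factor hardness for general Densest $k$-Subgraph
under a standard worst-case assumption is not addressed here.

\appendix
\section{Complete proof of the converse reduction}\label{sec:converse}

\begin{proof}[Proof of Proposition~\ref{prop:converse}]
For a set $S_0$ of at most $\log N$ left vertices, let $B(S_0)$ be its
common neighborhood on the right.  Let $A(S_0)$ be the set of left
vertices adjacent to at least half of $B(S_0)$.  There are at most
$(N+1)^{\log N}$ such pairs of sets.

Every biclique $(S,T)$ with $T\ne\varnothing$ lies in one of these pairs.
Start with $S_0=\varnothing$.  While some vertex of $S$ is adjacent to
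fewer than half of $B(S_0)$, add it to $S_0$.  Each step at least halves
$B(S_0)$, which always contains $T$.  The process stops within $\log N$
steps, and then $S\subseteq A(S_0)$.

In the NO case, every pair has a side of size less than $K/20$.
Otherwise averaging gives subsets of size $\lceil K/20\rceil$ on each side
with at least $K^2/800$ edges between them, and these extend to a
$2K$-vertex set of density greater than $1/2000$.  In the YES case, some
pair has both sides of size at least $K$.  Enumerating the pairs gives the
deterministic algorithm.

For the reduction, put $r=\lceil2\log^2N\rceil$.  If $K\le2r$, ask
directly whether the graph contains $K_{K,K}$.  Otherwise keep each vertex
independently with probability $2r/K$, and ask whether the sample contains
$K_{r,r}$.  In the YES case it does with probability at least
$1-2e^{-r/4}$.  In the NO case, a sampled $K_{r,r}$ requires $r$ vertices
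from the smaller side of some pair.  The probability of this is at most
$(N+1)^{\log N}(e/10)^r=o(1)$.

Finally, deciding whether a bipartite graph contains $K_{u,u}$ reduces to
$2u$-Clique.  Take $u$ copies of each side, with no edges inside a copy.
Between different copies of the same side, join distinct vertices.
Between opposite sides, use the original edges.  In both cases above
$u\le2r=O(\log^2N)$.
\end{proof}

\end{document}
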